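\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[left=3truecm,right=2.5truecm,top=2.5truecm,bottom=2.5truecm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Orbit closures of adelic diagonal groups]
{Orbit closures of adelic diagonal groups in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global field with adele ring $\A$, and let $T_S$ be the group of diagonal matrices in $\GL_n(\A)$ supported on a set $S$ of places. The description of all $T_S$-orbit closures in $\GL_n(\A)/\GL_n(K)$ is the adelic form of a problem of Margulis. We solve it for every $n$, with no hypothesis on the orbit, when $S$ has Dirichlet density greater than $1/2$. This includes the case of all places. The results are as follows.
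\begin{itemize}
\item Every orbit closure is a closed orbit of a conjugate of a block diagonal group. The blocks are determined by an explicit rationality condition.
\item Fix $n$ independent linear forms over $\Z_p$ for each $p$ in a set of primes of density greater than $1/2$. The sublattices of $\Z^n$ cut out by congruences in these forms are dense in the space of lattices, unless the forms respect a rational splitting of $\Q^n$.
\item Both statements fail for a set of density exactly $1/2$.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field and $\A$ its ring of adeles. For a set $S$ of places of $K$, let $\A_S$ be the restricted product of the completions $K_v$ over $v\in S$. Write $G=\GL_n$, and let $T$ be the subgroup of diagonal matrices. The group $T_S:=T(\A_S)$ acts by left translation on
\[
X=G(\A)/G(K).
\]
When $K=\Q$ and $S$ consists of the real place, this action lies above the action of the diagonal group on the space of lattices in $\R^n$.

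Margulis \cite{Margulis} conjectured that orbit closures of higher rank diagonal groups are homogeneous, that is, are themselves orbits of closed subgroups, except when a rank one factor is present. The problem goes back to the work of Cassels and Swinnerton-Dyer \cite{CSD} on Littlewood's conjecture. Homogeneity is known for some special classes of orbits.

\begin{thm}[Lindenstrauss--Weiss \cite{LW}]\label{LWthm}
Let $n\ge3$. If the closure of an orbit of the diagonal group in $\SL_n(\R)/\SL_n(\Z)$ contains a compact orbit, then this closure is homogeneous.
\end{thm}

\begin{thm}[Tomanov \cite{Tomanov}]\label{Tthm}
Let $K$ be a number field which is not a CM field, and let $S$ be a finite set of at least three places containing the archimedean ones. Let $\mathcal O_S$ be the ring of $S$-integers. Suppose that a point of $\SL_n(\A_S)/\SL_n(\mathcal O_S)$ has a divergent orbit under the diagonal group of $\SL_n(K_v)$ for each $v\in S$. Then its orbit under the whole diagonal group has homogeneous closure.
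\end{thm}

For general orbits the picture is incomplete. Maucourant \cite{Maucourant}, Shapira \cite{Shapira} and Tomanov \cite{Tomanov} found orbit closures which are not homogeneous. The measure classification of Einsiedler, Katok and Lindenstrauss \cite{EKL} requires positive entropy.

More is known about measures when all places act. Lindenstrauss \cite{Lindenstrauss} proved that Haar measure is the only probability measure on $\SL_2(\A)/\SL_2(\Q)$ invariant under the adelic diagonal group. Einsiedler, Fishman and Shapira \cite{EFS} used adelic measure rigidity to solve Boshernitzan's problem on the partial quotients of the multiples of a real number. Such results do not describe orbit closures, because averages along an orbit may lose their mass in the cusp. For $n=2$, Aka and Gonen Cohen \cite{AGC} recently excluded this loss for Hecke neighbours of measures of positive entropy.

Here we determine every orbit closure of the adelic diagonal group, for every $n$. To our knowledge, no such classification was available for any $n\ge3$. We need only slightly more than half of the places. Let $q_v$ be the size of the residue field at a non-archimedean place $v$, and let $\zeta_S(s)=\prod(1-q_v^{-s})^{-1}$, the product being over the non-archimedean $v\in S$. We call $S$ \emph{large} if
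\begin{equation}\label{large}
\limsup_{s\to1^+}\,(s-1)\,\zeta_S(s)^2=\infty .
\end{equation}
Every set of upper Dirichlet density greater than $1/2$ is large. A large set stays large when finitely many places are removed.

Let $g=(g_v)\in G(\A)$, and regard the rows of $g_v$ as linear forms on $K_v^n$. A decomposition $K^n=V_1\oplus\cdots\oplus V_k$ into non-zero $K$-subspaces is \emph{adapted to $g$ at $v$} if each row of $g_v$ vanishes on all but one of the $V_j$. It is \emph{adapted to $g$} if this holds at every $v\in S$. We call $g$ \emph{decomposable} if it has an adapted decomposition with $k\ge2$, and \emph{indecomposable} otherwise.

\begin{thm}\label{main}
Let $S$ be a large set of places of a global field $K$, and let $g\in\GL_n(\A)$. Choose a decomposition $K^n=V_1\oplus\cdots\oplus V_k$ adapted to $g$ with $k$ maximal, and put $H=\GL(V_1)\times\cdots\times\GL(V_k)$. Then
\begin{equation}\label{formula}
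\overline{T_S\,g\,G(K)}=g\,H(\A)\,G(K).
\end{equation}
Thus every $T_S$-orbit closure in $X$ is homogeneous, and the orbit of $gG(K)$ is dense if and only if $g$ is indecomposable.
\end{thm}

The set \eqref{formula} is invariant under the centre, so the theorem also classifies the orbit closures for $\mathrm{PGL}_n$.

The archimedean places need not belong to $S$, and this gives a statement about ordinary lattices. Let $\mathcal X_n$ be the space of lattices in $\R^n$ up to scaling. The family of all sublattices of $\Z^n$ of a given large index is nearly equidistributed in $\mathcal X_n$; see \cite{COU}. We consider a much thinner family. Let $\mathcal P$ be a set of primes. For each $p\in\mathcal P$ choose any matrix $\xi_p\in\GL_n(\Z_p)$, with rows $\xi_{p,1},\dots,\xi_{p,n}$. For positive integers $m_1,\dots,m_n$ with all prime factors in $\mathcal P$, put
\[
\Lambda(m)=\{w\in\Z^n:\ \xi_{p,i}\,w\in m_i\Z_p\ \text{ for all }p\in\mathcal P,\ 1\le i\le n\}.
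\]
For each $N$, at most $N^{o(1)}$ of these lattices have index $N$.

\begin{thm}\label{lattices}
Let $\mathcal P$ be large. The lattices $\Lambda(m)$ fail to be dense in $\mathcal X_n$ if and only if there is a splitting $\Q^n=V\oplus V'$ into non-zero subspaces such that every $\xi_{p,i}$ vanishes on $V$ or on $V'$.
\end{thm}

The constant $1/2$ cannot be improved in either result.

\begin{thm}\label{sharp}
For every $K$ there is a set $S$ of Dirichlet density $1/2$ such that \eqref{formula} fails for all $n$ and all $g$. For $n=2$ there are a set $\mathcal P$ of density $1/2$ and matrices $\xi_p$, admitting no splitting as in Theorem \ref{lattices}, such that every $\Lambda(m)$ is a square lattice.
\end{thm}

\begin{rem}
The proof uses no entropy and no measure classification. Its arithmetic input is that there are more than $O(Q)$ pairs of ideals supported on $S$ whose product has norm at most $Q$. This excludes bounded orbits. Large sets of primes were used for a related purpose, to bound entropy from below, by Bourgain and Lindenstrauss \cite{BL}. The other steps build on earlier ideas. Moving a lattice out of the cusp by diagonal matrices is a device of Margulis and of Tomanov and Weiss \cite{TW}. Lemma \ref{furst} adapts Furstenberg's argument on minimal sets \cite{Furstenberg}. Lemma \ref{line} is an isolation argument in the tradition of \cite{CSD,LW}, and it uses three places, as does Theorem \ref{Tthm}.
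\end{rem}

\begin{rem}
Theorem \ref{main} says nothing about finite $S$. In particular, Margulis' problem for a single place and Littlewood's conjecture are left untouched.
\end{rem}

Section \ref{prelim} fixes notation and collects approximation lemmas. Section \ref{proofmain} contains the proof of Theorem \ref{main}, and Section \ref{proofrest} those of Theorems \ref{lattices} and \ref{sharp}.

\section{Preliminaries}\label{prelim}

In this section and the next, $S$ is large and $S'$ is its complement. The absolute values $|\cdot|_v$ are normalised so that $|a|=\prod_v|a|_v$ is the modulus of the idele $a$. We embed $\A_S$ in $\A$ by inserting zeros. We embed $\A_S^*$ and $G(\A_S)$ in $\A^*$ and $G(\A)$ by inserting identity elements. The components of $x$ at $S$ and at $S'$ are written $x_S$ and $x_{S'}$. All the groups that occur are locally compact and metrisable, and \emph{bounded} means relatively compact.

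We use the following classical facts. See \cite{Weil} for the first three, \cite{MargulisBook} for the fourth and \cite{Springer} for the last.
\begin{enumerate}
\item[(F1)] The field $K$ is discrete in $\A$, the quotient $\A/K$ is compact, and each $K_v$ has dense image in it. Fix a non-trivial character $\psi$ of $\A/K$. The characters of $(\A/K)^m$ are the functions $\psi\circ\mu$, where $\mu$ is a linear form with coefficients in $K$.
\item[(F2)] Ideles $a$ with $|a|\asymp1$ have bounded image in $\A^*/K^*$.
\item[(F3)] The function $\zeta_K$ has a simple pole at $s=1$. If $\chi$ is a non-trivial unitary character of $\A^*/K^*$, then $L(s,\chi)$ is holomorphic at $s=1$.
\item[(F4)] The space $\SL_m(\A)/\SL_m(K)$ has finite volume, and $\SL_m(K_v)\SL_m(K)$ is dense in $\SL_m(\A)$ for every $v$.
\item[(F5)] Let $U$ be the upper unipotent group. Then $U(\A)/U(K)$ is compact. There are a compact set $C_0$ and a number $c_0>0$ such that
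\[
G(\A)=C_0\,\{t\in T(\A):|t_i|\le c_0|t_{i+1}|\text{ for }i<n\}\,U(\A)\,G(K).
\]
\end{enumerate}

Put $Z(g)=\overline{T_S\,g\,G(K)}$. Let $\mathcal N$ be the group of those $\nu\in G(\A)$ for which $\nu_v$ is a permutation matrix at every $v\in S$. It normalises $T_S$, so
\[
Z(\nu g\gamma)=\nu Z(g)\qquad(\nu\in\mathcal N,\ \gamma\in G(K)).
\]
The elements $g$ and $\nu g$ have the same adapted decompositions.

A partition of $\{1,\dots,n\}$ into subsets, called \emph{blocks}, determines a \emph{block group} $L=\prod_I\GL(K^I)$. We write $l_I$ for the components of $l\in L$. For distinct blocks $I$ and $J$, let $M_{IJ}$ be the space of $n\times n$ matrices supported on $I\times J$, and put $u(Y)=1+Y$ for $Y\in M_{IJ}$. Let $d_I(a)$ be the diagonal matrix with entries $a$ on $I$ and $1$ elsewhere. It is central in $L$. Conjugation by it multiplies $M_{IJ}$ by $a$ and $M_{JI}$ by $a^{-1}$.

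The set $L(\A)G(K)$ is closed. Indeed, $L$ is the centraliser of a diagonal matrix $D$ over $K$. Hence $h\in L(\A)G(K)$ if and only if $h^{-1}Dh$ lies in the $G(K)$-conjugacy class of $D$, and this class is closed by (F1).

\begin{lem}\label{dense}
The group $K^*\A_S^*$ is dense in $\A^*$. Equivalently, $K^*$ is dense in $\A_{S'}^*$.
\end{lem}

\begin{proof}
Otherwise some non-trivial unitary character $\chi$ of $\A^*/K^*$ is trivial on $\A_S^*$. Let $\pi_v$ be a uniformiser at $v$. Summing over the non-archimedean places where $\chi$ is unramified, we have for $s>1$
\[
\log|\zeta_K(s)L(s,\chi)|=\sum_v\frac{1+\operatorname{Re}\chi(\pi_v)}{q_v^{s}}+O(1)\ge2\log\zeta_S(s)+O(1).
\]
By (F3), this contradicts \eqref{large}.
\end{proof}

\begin{lem}\label{transitive}
Let $L$ be a block group and let $O,O'\subset L(\A)$ be non-empty open sets. Then $T_S\,O\,L(K)$ meets $O'$.
\end{lem}

\begin{proof}
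After shrinking $O$ and $O'$ to product sets, we may assume that $L=\GL_m$. By Lemma \ref{dense}, $T_S\,\SL_m(\A)\,L(K)$ is dense in $L(\A)$. So the sets $T_SOL(K)$ and $T_SO'L(K)$ meet $\SL_m(\A)$ in non-empty open sets. Fix $v\in S$. It suffices to show that the diagonal group of $\SL_m(K_v)$ is ergodic on $\SL_m(\A)/\SL_m(K)$, for then both intersections have full measure.

By Mautner's lemma, an invariant $L^2$ function is invariant under every elementary unipotent subgroup of $\SL_m(K_v)$, and hence under $\SL_m(K_v)$. This subgroup is normal in $\SL_m(\A)$. The function is therefore right invariant under $\SL_m(K_v)\SL_m(K)$, and is constant by (F4).
\end{proof}

\begin{lem}\label{parabolic}
Let $L'$ be obtained from a block group $L$ by merging two blocks $I$ and $J$, and let $P=L\,u(M_{IJ})$. Then $P(\A)L'(K)$ is dense in $L'(\A)$.
\end{lem}

\begin{proof}
A basic open set of $L'(\A)$ has the form $O_E\times\prod_{v\notin E}L'(\mathcal O_v)$, where $E$ is finite and $\mathcal O_v$ is the ring of integers of $K_v$. By weak approximation, $O_E$ contains some $\gamma\in L'(K)$. The group $P$ is parabolic in $L'$. So for $v\notin E$ the Iwasawa decomposition gives $p_v\in P(K_v)$ with $p_v\gamma\in L'(\mathcal O_v)$, and we may take $p_v=1$ for almost all $v$. Put $p_v=1$ for $v\in E$. Then $p\gamma$ lies in the given open set.
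\end{proof}

\begin{lem}\label{units}
Let $E\subset S$ be finite with $\#E\ge3$, let $v_0\in E$, and let $R_k\to\infty$. Along a subsequence there are $\theta_k\in\A_E^*$ and $\rho_k\in K^*$ such that $\rho_k/\theta_k$ converges to some $e\in\A^*$ and
\[
|\theta_k|_{v_0}\asymp R_k,\qquad R_k^{-1/2}\ll|\theta_k|_v\ll1\quad(v\in E\setminus\{v_0\}).
\]
\end{lem}

\begin{proof}
Take $\theta_k$ of size $\asymp R_k$ at $v_0$, of size $\asymp R_k^{-1/2}$ at two other places of $E$, and equal to $1$ elsewhere. Then $|\theta_k|\asymp1$, and (F2) applies.
\end{proof}

\begin{lem}\label{witness}
If $g$ is indecomposable, there is a finite set $E\subset S$ with $\#E\ge3$ such that no decomposition with two or more summands is adapted to $g$ at every $v\in E$.
\end{lem}

\begin{proof}
It is enough to consider two summands. Suppose that $V\oplus V'$ is adapted at $v$. Since $g_v$ is invertible, $V\otimes K_v$ is the common kernel of a subset of the rows, and $V'\otimes K_v$ is the common kernel of the other rows. So the decompositions adapted at $v$ form a finite set. The intersection of these finite sets over $v\in S$ is empty. Hence finitely many of them already have empty intersection.
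\end{proof}

\begin{lem}\label{siegel}
Fix a place $v_1$ and let $A^+=\{a\in T(K_{v_1}):|a_1|_{v_1}\le\cdots\le|a_n|_{v_1}\}$. Then $G(\A)=C\,A^+G(K)$ for some compact set $C$.
\end{lem}

\begin{proof}
By (F2), the diagonal element in (F5) can be written $t=t'a\tau$, with $t'$ bounded, $a\in A^+$ and $\tau\in T(K)$. Since $\tau$ normalises $U(\A)$, every element of $G(\A)$ lies in $C_0\,t'a\,u\,G(K)$ with $u$ in a fixed compact subset of $U(\A)$. Finally, $aua^{-1}$ is bounded for $a\in A^+$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

We first show that every orbit is unbounded modulo the centre, and deduce that it has a decomposable limit point. We then show that a block group contained in the closure of an indecomposable orbit can always be enlarged. We assume $n\ge2$ until the last subsection.

\subsection{Unboundedness}
For $h\in G(\A)$ put
\[
\delta(h)=\inf_{w\in K^n\setminus\{0\}}\frac{\|hw\|^n}{|\det h|},\qquad\text{where }\|y\|=\prod_v\max_i|y_i|_v .
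\]
The function $\delta$ is invariant under scalar ideles and under right multiplication by $G(K)$. It is bounded away from zero on compact sets, since $\|w\|\ge1$ by the product formula.

\begin{lem}\label{count}
For every $g\in G(\A)$ we have $\inf_{t\in T_S}\delta(tg)=0$.
\end{lem}

\begin{proof}
Suppose that $\delta(tg)\ge c>0$ for all $t\in T_S$. Fix a place $v_1$, and let $S_0$ be the set of non-archimedean places in $S\setminus\{v_1\}$. Let $\mathcal D$ be the monoid of ideles generated by one uniformiser $\pi_v\in K_v^*$ for each $v\in S_0$. Put $N(a)=|a|^{-1}$ for $a\in\mathcal D$. For $Q\ge1$ and $a,b\in\mathcal D$, let $B_Q(a,b)$ be the set of $y\in\A^n$ such that
\[
\max_i|y_i|_{v_1}^n\le C_1Q,\qquad \max_i|y_i|_v\le1\quad(v\ne v_1),
\]
\[
|y_1|_v\le|a|_v,\qquad|y_2|_v\le|b|_v\qquad(v\in S_0).
\]
This box has volume $\asymp C_1Q/N(ab)$. Halve its archimedean components and apply the pigeonhole principle in the compact group $\A^n/gK^n$. We find that, if the constant $C_1$ is large enough, then $B_Q(a,b)$ contains a non-zero point of $gK^n$ whenever $N(ab)\le Q$.

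All these points lie in $B_Q(1,1)$. That box is covered by $O(Q)$ translates of a fixed compact set, so it contains $O(Q)$ points of $gK^n$.

Fix a non-zero $y\in gK^n\cap B_Q(1,1)$, and consider all pairs $(a,b)$ with $y\in B_Q(a,b)$. For such a pair, $t=\diag(a^{-1},b^{-1},1,\dots,1)$ belongs to $T_S$ and $ty\in B_Q(1,1)$. Therefore
\[
c\le\delta(tg)\le\frac{C_1Q}{N(ab)\,|\det g|},
\]
which gives $N(ab)\le C_2Q$ with $C_2$ independent of $y$ and $Q$. So these pairs form a finite set. The set is closed under taking least common multiples in each coordinate, and hence has a member $(a_0,b_0)$ divisible by all the others. A member with $N(ab)>Q/2$ is then of the form $(a_0/a',b_0/b')$ with $N(a'b')<2C_2$. Thus $y$ belongs to only $O(1)$ of the boxes $B_Q(a,b)$ with $N(ab)>Q/2$.

It follows that
\[
\#\{(a,b)\in\mathcal D^2:Q/2<N(ab)\le Q\}\ll Q\qquad(Q\ge1).
\]
Summing over $Q=2^j$, we obtain for $1<s<2$
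\[
\zeta_{S_0}(s)^2=\sum_{a,b\in\mathcal D}N(ab)^{-s}\ll\sum_{j\ge0}2^{j(1-s)}\ll\frac1{s-1}.
\]
This is impossible, because $S_0$ is large.
\end{proof}

\subsection{Decomposable limit points}

\begin{lem}\label{oneplace}
Let $g\in G(\A)$ and $v_1\in S$. There are $z\in Z(g)$, a permutation matrix $\sigma$ and an integer $1\le p<n$ such that the lower left $(n-p)\times p$ block of $\sigma^{-1}z_{v_1}$ is zero.
\end{lem}

\begin{proof}
By Lemmas \ref{count} and \ref{siegel}, the set $Z(g)$ contains elements $c_ka_k$, with $c_k\in C$ and $a_k\in A^+$, such that $\delta(c_ka_k)\to0$. Hence $a_k$ is unbounded modulo scalars. Passing to a subsequence, we have $|a_{k,p}/a_{k,p+1}|_{v_1}\to0$ for some $p$.

Gaussian elimination with a largest pivot in each column gives $(c_k)_{v_1}=\sigma f_kb_k$. Here $\sigma$ is a permutation matrix, which we may take independent of $k$. The matrix $f_k$ is lower unipotent with entries of absolute value at most $1$, and $b_k$ is upper triangular and bounded in $G(K_{v_1})$.

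Multiply $c_ka_k$ on the left by $\sigma a_k^{-1}\sigma^{-1}\in T(K_{v_1})$. This changes only the component at $v_1$, which becomes
\[
\sigma\,(a_k^{-1}f_ka_k)\,(a_k^{-1}b_ka_k).
\]
For $i<j$, the $(j,i)$ entry of $a_k^{-1}f_ka_k$ has absolute value at most $|a_{k,i}/a_{k,j}|_{v_1}$. So this matrix is bounded, and its lower left $(n-p)\times p$ block tends to zero. Also $a_k^{-1}b_ka_k=b_k'u_k$, where $b_k'$ is the diagonal part of $b_k$ and $u_k\in U(K_{v_1})$.

We have thus found elements $c_k'u_k\in Z(g)$ with $c_k'$ bounded. Choose $\gamma_k\in U(K)$ so that $u_k\gamma_k$ is bounded in $U(\A)$. Any limit point $z$ of $c_k'u_k\gamma_k$ has the required property.
\end{proof}

The next lemma will remove the upper right block.

\begin{lem}\label{furst}
Suppose that $S'\ne\emptyset$. Let $K^*$ act on $\A_{S'}^*\times(\A/K)^m$ by $r(s,y)=(r_{S'}s,ry)$. Every non-empty closed invariant set contains a point $(1,y)$ with $y$ represented by an element of $\A_{S'}^m$.
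\end{lem}

\begin{proof}
By Lemma \ref{dense} and the compactness of $\A/K$, every non-empty closed invariant set meets the compact fibre over $s=1$. By Zorn's lemma it therefore contains a minimal such set. The projection of a minimal set to $\A_{S'}^*\times\A/K$, along any one of the $m$ coordinates, is closed and minimal. So it suffices to take $m=1$ and prove the following: if $\mathcal M$ is minimal, $y\in\A$ and $(1,y)\in\mathcal M$, then $y\in\A_{S'}+K$.

Suppose not. Then there is a set $E\subset S$ of three places such that $y_E$ is not the image of an element of $K$. By Lemma \ref{dense} there are distinct $r_k\in K^*$ with $(r_k)_{S'}\to1$, and we may assume that $r_ky$ converges in $\A/K$. For suitable $\kappa_k\in K$ we then have
\[
x_k:=(r_{k+1}-r_k)y-\kappa_k\to0\quad\text{in }\A .
\]
By the choice of $E$, the number $\epsilon_k=\max_{v\in E}|x_k|_v$ is positive. Along a subsequence the maximum is attained at a fixed place $v_0$. Apply Lemma \ref{units} with $R_k=1/\epsilon_k$. Along a further subsequence, $\rho_kx_k$ converges to a non-zero adele $x$ supported at $v_0$. Taking limits of $\rho_kr_k(1,y)$ and $\rho_kr_{k+1}(1,y)$, we find two points
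\[
(e_{S'},y'),\ (e_{S'},y'+x)\in\mathcal M .
\]

Let $\mathcal M_1\subset\A/K$ be the fibre of $\mathcal M$ over $1$, and let $b\in K_{v_0}^*$. By Lemma \ref{dense} for $S\setminus\{v_0\}$, there is a sequence of $r\in K^*$ with $r_{S'}\to e_{S'}^{-1}$ and $r_{v_0}\to b$. Applying it to the two points shows that $bx\in\mathcal M_1-\mathcal M_1$. These elements are dense in $\A/K$ by (F1), so
\begin{equation}\label{difference}
\mathcal M_1-\mathcal M_1=\A/K .
\end{equation}

For $\eta\in\A_{S'}$, the homeomorphism $(s,y)\mapsto(s,y+s\eta)$ commutes with the action. It carries $\mathcal M$ to a minimal set. This set meets $\mathcal M$ by \eqref{difference}, and so equals $\mathcal M$. Hence $\mathcal M_1$ is invariant under translation by $\A_{S'}$, which is dense in $\A/K$. In particular $0\in\mathcal M_1$. Minimality now forces $\mathcal M\subset\A_{S'}^*\times\{0\}$, so $y\in K$. This is a contradiction.
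\end{proof}

\begin{lem}\label{limit}
If $S'\ne\emptyset$, then $Z(g)$ contains a decomposable element for every $g\in G(\A)$.
\end{lem}

\begin{proof}
Take $z,\sigma,p,v_1$ as in Lemma \ref{oneplace}. Let $L$ have the blocks $I=\{1,\dots,p\}$ and $J=\{p+1,\dots,n\}$. At each $v\in S$, permute the rows of $z_v$ so that the upper left $p\times p$ minor is non-zero, and is a unit whenever $z_v\in G(\mathcal O_v)$. At $v_1$ we use $\sigma^{-1}$. Block elimination gives
\[
z=\nu\,u(W)\,l\,u(Y),
\]
with $\nu\in\mathcal N$, $W\in M_{JI}(\A_S)$, $l\in L(\A_S)$, $Y\in M_{IJ}(\A_S)$ and $W_{v_1}=0$.

Put $Z'=\nu^{-1}Z(g)$. For $r\in K^*$, multiply $\nu^{-1}z$ on the left by $d_I(r_S)$ and on the right by $d_I(r)^{-1}$. This gives
\begin{equation}\label{conj}
d_I(r_{S'})^{-1}\,u(r^{-1}W)\,l\,u(rY)\in Z' .
\end{equation}
There are $\theta_k\in\A_S^*$ with $|\theta_k|\asymp1$ and $\theta_k^{-1}W\to0$. To find them, take $\theta_k$ of size at least $k$ at the first $k$ places of $S\setminus\{v_1\}$, compensate at $v_1$, and put $1$ elsewhere. By (F2), along a subsequence there are $r_k\in K^*$ such that $r_k/\theta_k$ converges in $\A^*$. Then $r_k^{-1}W\to0$ and $(r_k)_{S'}$ converges. We may also assume that $r_kY$ converges modulo $M_{IJ}(K)$. By \eqref{conj}, the closed set
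\[
\{(s,Y')\in\A_{S'}^*\times M_{IJ}(\A)/M_{IJ}(K):\ d_I(s)^{-1}\,l\,u(Y')\in Z'\}
\]
is therefore non-empty. The computation behind \eqref{conj} shows that it is invariant under the action in Lemma \ref{furst}. Hence $\nu\,l\,u(Y')\in Z(g)$ for some $Y'\in M_{IJ}(\A_{S'})$. The decomposition $K^I\oplus K^J$ is adapted to this element.
\end{proof}

\subsection{Merging two blocks}
In this subsection $g$ is indecomposable, and $L\ne G$ is a block group with $L(\A)\subset Z(g)$. For distinct blocks $I,J$ and a non-zero matrix $w\in M_{IJ}(K)$, define
\[
\Omega_w=\{l\in L(\A):\ l\,u(\A w)\subset Z(g)\}.
\]
This set is closed and left invariant under $T_S$. It is also invariant under the $K$-points of the centre of $L$, since these normalise $u(\A w)$. By Lemma \ref{dense}, it is therefore invariant under the whole centre of $L(\A)$.

\begin{lem}\label{line}
The sets $\Omega_w$ cover $L(\A)$.
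\end{lem}

\begin{proof}
Let $l\in L(\A)$, and choose $z_k\in T_S\,g\,G(K)$ with $z_k\to l$. Take $E$ from Lemma \ref{witness}. Let $\epsilon_k$ be the largest absolute value, at the places of $E$, of an entry of $z_k$ outside the diagonal blocks. Then $\epsilon_k\to0$. Moreover $\epsilon_k>0$. For if $z_k=tg\gamma$ were block diagonal at all $v\in E$, then the decomposition $\bigoplus_I\gamma K^I$ would be adapted to $g$ at those places.

Along a subsequence, $\epsilon_k$ is attained at a fixed place $v_0$ and in a fixed block $I\times J$. Apply Lemma \ref{units} with $R_k=\epsilon_k^{-1/2}$, and put $c(a)=d_I(a)d_J(a)^{-1}$. Conjugation by $c(\theta_k)$ fixes the diagonal blocks and changes nothing outside $E$. It multiplies the block $I\times J$ by $\theta_k^2$, and every other block by $\theta_k^j$ for some $-2\le j\le1$.

After this conjugation, the block $I\times J$ of $z_k$ has size $\asymp1$ at $v_0$. The other off-diagonal blocks at $v_0$, and all off-diagonal blocks at the other places of $E$, have size $\ll R_k\epsilon_k=\epsilon_k^{1/2}$. So, along a subsequence,
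\[
c(\theta_k)\,z_k\,c(\theta_k)^{-1}\to l+Y_0,\qquad 0\ne Y_0\in M_{IJ}(K_{v_0}).
\]
The elements $c(\theta_k)z_kc(\rho_k)^{-1}$ lie in $Z(g)$ and tend to $(l+Y_0)c(e)^{-1}$. Thus
\[
l'u(Y)\in Z(g),\qquad\text{where } l'=l\,c(e)^{-1}\text{ and }0\ne Y\in M_{IJ}(K_{v_0}).
\]

As in \eqref{conj}, we have $d_I(r_{S'})^{-1}l'u(r_{v_0}Y)\in Z(g)$ for every $r\in K^*$. Lemma \ref{dense} for $S\setminus\{v_0\}$ now gives $l'u(K_{v_0}Y)\subset Z(g)$. Hence $l'u(F)\subset Z(g)$, where $F$ is the closure of the group $K_{v_0}Y+M_{IJ}(K)$ in $M_{IJ}(\A)$.

By (F1), the characters trivial on $F$ are the $\psi\circ\mu$ for which $\mu$ is a $K$-linear form with $\mu(Y)=0$. Since $Y\ne0$, these forms make up a proper subspace of the dual of $M_{IJ}(K)$. So they all vanish at some non-zero $w\in M_{IJ}(K)$. By duality $\A w\subset F$, which means that $l'\in\Omega_w$. As $c(e)$ is central in $L(\A)$, we conclude that $l\in\Omega_w$.
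\end{proof}

\begin{lem}\label{merge}
We have $L'(\A)\subset Z(g)$ for some $L'$ obtained by merging two blocks of $L$.
\end{lem}

\begin{proof}
There are countably many sets $\Omega_w$. By Lemma \ref{line} and Baire's theorem, one of them contains a non-empty open subset $O$ of $L(\A)$. Fix this $w\in M_{IJ}(K)$ and a place $v$. List the non-zero linear forms on $M_{IJ}(K)$ as $\mu_1,\mu_2,\dots$. The conjugates $\gamma^{-1}w\gamma$, with $\gamma\in L(K)$, span $M_{IJ}(K)$. So the rational function
\[
\phi_k(\gamma)=\prod_{j\le k}\mu_j(\gamma^{-1}w\gamma)
\]
is non-zero on a dense open subset of $L(K_v)$.

Let $l\in L(\A)$, and let $(O_k)$ be a decreasing basis of open neighbourhoods of $l$. We can choose non-empty open subsets of $O$ and of $O_k$ such that $\phi_k(o_v^{-1}o_v')\ne0$ for all $o$ in the first and $o'$ in the second. Apply Lemma \ref{transitive} to these subsets, with $S\setminus\{v\}$ in place of $S$. We obtain $l_k=t_ko_k\gamma_k\in O_k$, where $t_k\in T_{S\setminus\{v\}}$, $o_k\in O$ and $\gamma_k\in L(K)$. Comparing components at $v$ shows that $\phi_k(\gamma_k)\ne0$. Put $w_k=\gamma_k^{-1}w\gamma_k$. Then $l_k\to l$ and
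\begin{equation}\label{lines}
l_k\,u(\A w_k)=t_ko_k\,u(\A w)\,\gamma_k\subset Z(g).
\end{equation}

Let $F_k$ be the image of $\A w_k$ in $M_{IJ}(\A)/M_{IJ}(K)$. It is a compact subgroup, and $\psi\circ\mu_j$ is non-trivial on it for $j\le k$. By Weyl's criterion, the Haar measures of the $F_k$ converge to the Haar measure of the whole quotient. So every point of the quotient is a limit of points $y_k\in F_k$. With \eqref{lines}, this gives $l\,u(M_{IJ}(\A))\subset Z(g)$. Since $l$ was arbitrary, Lemma \ref{parabolic} finishes the proof.
\end{proof}

\subsection{The induction}
We prove Theorem \ref{main} by induction on $n$, for all large $S$ at once. The case $n=1$ is Lemma \ref{dense}.

Suppose first that $g$ is decomposable. Let the columns of $\gamma\in G(K)$ run through bases of $V_1,\dots,V_k$, so that $L=\gamma^{-1}H\gamma$ is a block group. For $v\in S$, each row of the invertible matrix $g_v\gamma$ is supported on one block. Hence $g\gamma=\nu l$ with $\nu\in\mathcal N$ and $l\in L(\A_S)$. Each $l_I$ is indecomposable, because $k$ is maximal. By the induction hypothesis, $T_S\,l\,L(K)$ is dense in $L(\A)$. Since $L(\A)G(K)$ is closed,
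\[
Z(g)=\nu Z(l)=\nu L(\A)G(K)=gH(\A)G(K).
\]
This is a proper subset of $G(\A)$, being a countable union of nowhere dense sets.

Now let $g$ be indecomposable. We must show that $Z(g)=G(\A)$. Remove from $S$ one place outside the set $E$ of Lemma \ref{witness}. The set $S$ stays large, $g$ stays indecomposable, and $Z(g)$ can only shrink. So we may assume that $S'\ne\emptyset$.

By Lemma \ref{limit}, $Z(g)$ contains a decomposable element $z$. By the case just treated, $Z(g)\supset Z(z)\supset\nu L(\A)$ for some $\nu\in\mathcal N$ and some block group $L$. Replacing $g$ by the indecomposable element $\nu^{-1}g$, we may assume that $L(\A)\subset Z(g)$. After at most $n-1$ applications of Lemma \ref{merge}, we reach $Z(g)=G(\A)$. \qed

\section{Proofs of Theorems \ref{lattices} and \ref{sharp}}\label{proofrest}

\begin{proof}[Proof of Theorem \ref{lattices}]
Take $K=\Q$ and $S=\mathcal P$. Put $g_p=\xi_p$ for $p\in\mathcal P$, and $g_v=1$ at all other places. Define $\Pi:G(\A)\to\mathcal X_n$ by
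\[
\Pi(h)=h_\infty\{w\in\Q^n:\ h_pw\in\Z_p^n\text{ for all primes }p\}.
\]
This map is continuous, surjective and right invariant under $G(\Q)$. Up to a factor in $\prod_{p\in\mathcal P}T(\Z_p)$, every $t\in T_S$ is the $S$-component of $\diag(q/m_1,\dots,q/m_n)$, where $q$ and the $m_i$ are positive integers with prime factors in $\mathcal P$. Then $\Pi(tg)=q^{-1}\Lambda(m)$. If there is no splitting, then $g$ is indecomposable, and the $\Lambda(m)$ are dense by Theorem \ref{main}.

Conversely, suppose that a splitting exists, and let $\varpi$ be the projection onto $V$ along $V'$. Choose a positive integer $q$ such that $q\varpi$ is an integer matrix. Each form $\xi_{p,i}\varpi$ is either $\xi_{p,i}$ or zero. So $q\varpi$ maps every $\Lambda(m)$ into itself. The lattices mapped into themselves by $q\varpi$ form a closed subset of $\mathcal X_n$. It is a proper subset, because each such lattice has a non-zero point in $V\otimes\R$.
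\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $S$ be the set of places which split in a separable quadratic extension of $K$. It has Dirichlet density $1/2$. The associated quadratic character $\chi$ of $\A^*/K^*$ is trivial on $\A_S^*$. Hence $\chi\circ\det$ is constant on $\overline{T_S\,g\,G(K)}$. It is not constant on $gH(\A)$, so \eqref{formula} fails.

For the second assertion, let $\mathcal P$ be the set of primes $p\equiv1\pmod4$. Choose $i_p\in\Z_p$ with $i_p^2=-1$, and put
\[
\xi_p=\begin{pmatrix}1&i_p\\1&-i_p\end{pmatrix}\in\GL_2(\Z_p).
\]
Neither row vanishes at a non-zero rational vector, so there is no splitting. The rotation $(x,y)\mapsto(-y,x)$ multiplies the two forms $x\pm i_py$ by the units $\pm i_p$, and so it preserves every $\Lambda(m)$. Thus $\Lambda(m)$ is an ideal of $\Z[i]$. Every such ideal is principal, and is therefore a square lattice.
\end{proof}

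\end{document}
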